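\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\renewcommand{\qedsymbol}{$\blacksquare$}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\la}{\underline{\lambda}}
\newcommand{\um}{\underline{\mu}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\title{The possible Jordan forms for commuting nilpotent matrices with a bounded number of Jordan blocks}
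\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\parindent=0cm
\parskip=5pt

{\bf Abstract.} \emph{We study the set $\cC_k(\FF)$ of pairs of Jordan forms of commuting nilpotent matrices over $\FF$ with at most $k$ Jordan blocks each. In characteristic $0$ we show that these sets encode arbitrary Diophantine equations in the sizes of the blocks. Hence, for one fixed $k$, it is undecidable whether a given linear family of pairs of partitions contains a commuting pair. Over a finite field the opposite holds: for every $k$, the set $\cC_k(\FF)$ is described by a finite, computable list of linear inequalities and congruences.}

{\small {\bf Math. Subj. Class (2020):} 15A21, 15A27, 11U05}

\section{Introduction}

Which pairs of partitions are the Jordan forms of two commuting nilpotent matrices? Oblak \cite{oblak} began the systematic study of this question and found the largest Jordan block that a nilpotent matrix commuting with a given one can have. Ko\v sir's recent survey \cite{kosir} names the question as the central open problem of the subject.

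The generic Jordan form in a nilpotent commutator is now well understood (see Irving, Ko\v sir and Mastnak \cite{ikm}). Complete lists of the possible forms are known only in special cases. These include a single block \cite{oblak}, two partitions with two parts each (Oblak \cite{oblak2}), two equal blocks (Bogdani\'c et al.\ \cite{bdkos}) and hooks (Khatami and Ko\v sir \cite{kk}). Britnell and Wildon \cite{bw} showed that the answer depends on the field. The classification of commuting pairs up to similarity is wild (Gelfand and Ponomarev \cite{gp}), but this does not prevent their Jordan forms from having a simple description.

Once the numbers of blocks are fixed, the results of \cite{oblak} and \cite{kk} become finite lists of linear conditions on the sizes of the blocks. It is natural to ask whether the whole problem has an answer of this kind, with one finite list for each bound $k$ on the number of blocks. We settle this for all fields of characteristic $0$ and for all finite fields.

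In characteristic $0$ the answer is negative in a strong sense. Our main result (Theorem \ref{thm:main}) says that the set of natural solutions of any polynomial equation is obtained from the commuting pairs with a bounded number of blocks by imposing linear conditions and projecting. So there is a fixed $k$ for which no algorithm can tell whether a given linear family of pairs of partitions with at most $k$ parts contains a commuting pair (Corollary \ref{cor:main}). Over a finite field the answer is positive for every $k$, and the list can be computed (Theorem \ref{thm:finite}).

In Section \ref{sec:series} we show that only boundedly many coefficients of a matrix in a nilpotent commutator affect its Jordan form. Section \ref{sec:finite} treats finite fields. In Section \ref{sec:lattices} we read off both Jordan forms from a pair of lattices. We use this in Section \ref{sec:pattern} to construct partitions whose commuting forces a quadratic relation between the sizes of the blocks, and in Section \ref{sec:main} we prove the main result. We end with some examples.

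\section{Matrices over power series}\label{sec:series}

The \emph{shape} $\sh(B)$ of a nilpotent matrix $B$ is the partition formed by the sizes of its Jordan blocks. Let $\NN=\{0,1,2,\ldots\}$. We denote by $\cC_k(\FF)\subseteq\NN^k\times\NN^k$ the set of pairs $(\sh(B),\sh(A))$, padded with zeros, where $A$ and $B$ are commuting nilpotent matrices over $\FF$ with at most $k$ Jordan blocks each.

A subset of $\NN^n$ is \emph{linear} if it equals $v_0+\NN v_1+\ldots+\NN v_m$ for some $v_i\in\NN^n$. It is \emph{semilinear} if it is a finite union of linear sets. By the theorems of Presburger and of Ginsburg and Spanier \cite{gs}, the semilinear sets are exactly the sets that are first order definable in $(\NN,+)$, and exactly the finite Boolean combinations of linear inequalities and congruences. The translations are effective, and emptiness is decidable.

Write $\OO=\FF[[x]]$ and $\KK=\FF((x))$, and let $v$ be the valuation with $v(x)=1$ on an algebraic closure of $\KK$. Let $R=\FF[[x,y]]$ and $\mm=(x,y)$. We regard a commuting nilpotent pair as an $R$-module on which $x$ acts as $B$ and $y$ as $A$. Dimensions are over $\FF$.

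Fix $k$ and $l$. A quantity is \emph{bounded}, or $O(1)$, if it is bounded by a computable function of $k$ and $l$. Suppose that $\sh(B)=\la$ has exactly $k$ parts, and put
$$\Phi=\mathrm{diag}(x^{\lambda_1},\ldots,x^{\lambda_k}),\qquad M=\OO^k/\Phi\OO^k.$$
The matrices commuting with $B$ are the endomorphisms of the $\OO$-module $M$. As is well known, they are induced by the elements of the algebra
$$\cA=\{A\in M_k(\OO);\ A_{ij}\in x^{\lambda_i-\lambda_j}\OO\text{ for } i<j\},$$
which consists of all matrices preserving both $\OO^k$ and $\Phi\OO^k$. We call $A\in\cA$ \emph{admissible} if it is nilpotent modulo $x$ and $v(\det A)\le l$. Such an $A$ is nilpotent on $M$.

\begin{lemma}\label{lem:lift}
Every nilpotent endomorphism of $M$ with at most $l$ Jordan blocks is induced by an admissible matrix.
\end{lemma}

\begin{proof}
Let $A_0\in\cA$ induce it, and write $A_0\OO^k+\Phi\OO^k=D\OO^k$. Then $v(\det D)\le l$, $A_0=DA'$ and $\Phi=D\Phi'$, where the columns of $A'$ and $\Phi'$ together span $\OO^k$. By linear algebra modulo $x$ there is $C\in M_k(\FF)$ such that $A'+\Phi'C$ is invertible over $\OO$. Take $A=A_0+\Phi C$.
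\end{proof}

We use two standard facts.

(H) Let $\chi=\prod\chi_i$ have degree $k$, where the $\chi_i\in\OO[y]$ are monic and their pairwise resultants have bounded valuations. The polynomials $e_i$ of degree less than $k$ with $e_i\equiv\delta_{ij}\pmod{\chi_j}$ have coefficients in $x^{-O(1)}\OO$. Suppose that $\chi'\equiv\chi\pmod{x^n}$ is monic and $n$ exceeds a bounded threshold. By Hensel's lemma $\chi'=\prod\chi_i'$, with $\chi_i'\equiv\chi_i$ and $e_i'\equiv e_i$ modulo $x^{n-O(1)}$.

(I) Let $(e_i)$ and $(e_i')$ be complete systems of orthogonal idempotents in $x^{-O(1)}\cA$ that agree modulo $x^n\cA$, with $n$ large. Then $U=\sum e_ie_i'$ lies in $1+x^{n-O(1)}\cA$, and $e_i'=U^{-1}e_iU$.

A monic polynomial has \emph{slope} $s$ if all its roots have valuation $s$. The characteristic polynomial of an admissible $A$ factors over $\OO$ as $\chi_A=\prod\chi_s$, where $\chi_s$ has slope $s$. Each $s$ is a positive fraction with numerator at most $l$ and denominator at most $k$. Fact (H) applies, and it gives idempotents $e_s=e_s(A)\in x^{-O(1)}\cA$.

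Let $q=k!$. On the image of $e_s$, the eigenvalues of $T_s=x^{-qs}A^qe_s$ have valuation $0$. By the Cayley--Hamilton theorem, all its integer powers on that image lie in the $\OO$-span of $e_s,T_s,\ldots,T_s^{k-1}$. This span is contained in $x^{-O(1)}\cA$. Therefore
\begin{equation}\label{eq:power}
A^je_s\in x^{\lfloor js\rfloor-O(1)}\cA\qquad\text{for all } j\in\ZZ .
\end{equation}

The next lemma is a linear analogue of the boundedness principle for $F$-crystals (see Vasiu \cite{vasiu}). The point is that $c$ does not depend on $\la$.

\begin{lemma}\label{lem:det}
There is a bounded $c>l$ such that, if $A$ is admissible and $A'\in A+x^c\cA$, then $A'$ is admissible and has the same shape on $M$ as $A$.
\end{lemma}

\begin{proof}
Admissibility is clear. By (H) and (I), $A'$ is conjugate under a unit of $\cA$ to $A(1+\delta)$, where $\delta\in x^{c-O(1)}\cA$ commutes with all $e_s$. For $c$ large, \eqref{eq:power} gives
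$$A^{-i}\delta A^i=\sum_s(A^{-i}e_s)\,\delta\,(A^ie_s)\in x\cA\qquad\text{for all } i .$$
Hence $(A(1+\delta))^j=A^j(1+A^{1-j}\delta A^{j-1})\cdots(1+\delta)$ is the product of $A^j$ and a unit of $\cA$. So it has the same rank on $M$ as $A^j$.
\end{proof}

\section{The finite field case}\label{sec:finite}

\begin{theorem}\label{thm:finite}
If $\FF$ is finite, then $\cC_k(\FF)$ is semilinear for every $k$. A description of it can be computed from $k$ and $\FF$.
\end{theorem}

\begin{proof}
It is enough to treat $\la$ with exactly $k$ parts and $\um$ with at most $l$ parts. In this proof the bounds may also depend on $|\FF|$.

For a fixed Laurent polynomial $F$ over $\FF$, the valuation of $F(x,x^{n_1},\ldots,x^{n_m})$ is a definable function of $n_1,\ldots,n_m$. To see this, distinguish cases according to the relative order of the exponents of its finitely many terms. We will express the ranks of all powers of $A$ by such valuations.

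By Lemmas \ref{lem:lift} and \ref{lem:det} we need only consider admissible $A$ with $A_{ij}=a_{ij}x^{\max(\lambda_i-\lambda_j,0)}$, where the $a_{ij}\in\FF[x]$ have degrees less than $c$. There are finitely many arrays $a=(a_{ij})$.

The element $T_s$ is a unit of the ring $\OO[T_s]$, whose identity is $e_s$. The quotient of this ring by a bounded power of $x$ has bounded cardinality. So there is a bounded $\omega\ge1$, independent of $A$, with $T_s^{\omega n}\in e_s+x\cA$ for all $n$ and $s$. With $W=q\omega$ we get
\begin{equation}\label{eq:period}
A^{Wn}\in\Big(\sum_s x^{Wsn}e_s\Big)(1+x\cA).
\end{equation}

Next we replace the $e_s$ by rational expressions. Take a bounded $C$ that is large compared with $lW$, and let $\chi$ be the truncation of $\chi_A$ modulo $x^C$. It determines the slopes $s$ and the ranks $k_s$ of the $e_s$. Form the polynomials of (H) for the slope factorization of $\chi$, truncate them modulo $x^C$ and evaluate them at $A$. This gives matrices $Y_s\in e_s+x^{C-O(1)}\cA$.

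The principal $k_s\times k_s$ minors of $e_s$ sum to $1$. Hence there is an index set $I=I_s$ of size $k_s$ with $v(\det (Y_s)_{II})\le0$. For any such choice put
$$Y_s'=(Y_s)_{*I}\,\big((Y_s)_{II}\big)^{-1}\,(Y_s)_{I*}.$$
By the Cayley--Hamilton theorem the middle factor lies in the corresponding corner of $x^{-O(1)}\cA$. The same formula applied to $e_s$ returns $e_s$. Thus $Y_s'\in e_s+x^{C-O(1)}\cA$, and $Y_s'$ has rank $k_s$.

Let $S=\sum Y_s'$. The matrices $S^{-1}Y_s'$ sum to $1$ and their ranks sum to $k$, so they are orthogonal idempotents. By (I) we have $Y_s'=SU^{-1}e_sU$, with $S,U\in1+x^{C-O(1)}\cA$. For $0\le r<W$ the matrix $A^rSU^{-1}A^{-r}$ is a unit of $\cA$, since $A^{-1}\in x^{-l}\cA$. By \eqref{eq:period}, the matrix
$$Z=A^r\sum_s x^{Wsn}Y_s'$$
is therefore obtained from $A^{Wn+r}$ by multiplying on both sides by units of $\cA$. Hence $\dim M/A^{Wn+r}M$ is the least valuation of a $k\times k$ minor of $(Z\mid\Phi)$.

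There are finitely many choices of $(a,\chi,(I_s))$. For each of them, the conditions $\chi_A\equiv\chi\pmod{x^C}$ and $v(\det(Y_s)_{I_sI_s})\le0$ are definable conditions on $\la$. For each $r$, the entries of $Z$ are fixed rational functions of $x,x^{\lambda_1},\ldots,x^{\lambda_k},x^n$. So $\dim M/A^jM$ is a definable function of $(\la,j)$. Finally, $A$ has shape $\um$ if and only if this function equals $\sum_i\min(j,\mu_i)$ for all $j$. All the steps are effective.
\end{proof}

\section{Lattices and separated shapes}\label{sec:lattices}

Let $V=\bigoplus V_i$ be a finite sum of nonzero finite-dimensional $\KK$-spaces. Let $y$ be an operator that preserves each $V_i$ and has nonzero eigenvalues of positive valuation. By a \emph{lattice} we mean a $y$-stable $\OO$-lattice. It is an $R$-module, free over both $\FF[[x]]$ and $\FF[[y]]$. For two lattices write
$$[\Lambda:\Lambda']=\dim\Lambda/(\Lambda\cap\Lambda')-\dim\Lambda'/(\Lambda\cap\Lambda').$$
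Let $V_I=\bigoplus_{i\in I}V_i$, with projection $\pr_I$. Given lattices $L$, $J$ and a total order of the indices, put
$$L_i=\pr_i(L\cap V_{\ge i})=\pr_{\le i}(L)\cap V_i,\qquad J_i=\pr_i(J\cap V_{\le i})=\pr_{\ge i}(J)\cap V_i .$$
These are the retractions familiar from the theory of affine Springer fibres \cite{kl}. Note that $J$ is filtered in the opposite direction. If $\widetilde L=\mathrm{Hom}_\OO(J,\OO)\subseteq V^*$, then the dual of $J_i$ is $\widetilde L_i$, defined in the same way as $L_i$.

\begin{lemma}\label{lem:split}
Let $u\in\{x,y\}$. Suppose that there are disjoint intervals $[\alpha_i,\beta_i]$ of positive integers such that
$$u^{\beta_i}\pr_iL\subseteq J\qquad\text{and}\qquad\pr_iJ\subseteq u^{\alpha_i}L .$$
Order the indices so that the intervals decrease. Then the shape of $u$ on $L/J$ is the union of its shapes on the $L_i/J_i$. The $i$-th of these is nonempty and has all its parts in $[\alpha_i,\beta_i]$.
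\end{lemma}

\begin{proof}
We have $J\subseteq L$ and $u^{\beta_i}L_i\subseteq J_i\subseteq u^{\alpha_i}L_i$, which gives the last claim. Given $n\ge0$, choose $i$ such that $n\le\alpha_j$ for $j<i$ and $n\ge\beta_j$ for $j>i$. By the hypothesis,
$$u^nL+J=u^n\pr_{\le i}L+\pr_{\ge i}J .$$
This lattice meets $V_i$ in $u^nL_i+J_i$, and its image in $V/V_i$ is $u^n\pr_{<i}L\oplus\pr_{>i}J$. So its index with respect to $\bigoplus_j(u^nL_j+J_j)$ is $0$. The index of $L$ with respect to $\bigoplus_j L_j$ is also $0$. Thus $[L:u^nL+J]=\sum_j[L_j:u^nL_j+J_j]$ for all $n$.
\end{proof}

A \emph{pattern} is a finite set of \emph{pieces} $i$, each with positive integers $r_i,t_i$ and positive rationals $a_i,b_i$ such that $r_ia_i=t_ib_i$. The slope of a piece is $s_i=t_i/r_i=a_i/b_i$. Put $k=\sum r_i$ and $l=\sum t_i$. The pattern is \emph{generic} if, for $i\ne j$, the ratio $a_i/b_j$ is not a fraction with numerator at most $l$ and denominator at most $k$. Then the $a_i$ are distinct, and so are the $b_i$. The \emph{$x$-order} lists the pieces by decreasing $a_i$, and the \emph{$y$-order} by decreasing $b_i$. We write $L_i^u$ and $J_i^u$ for the lattices defined by the $u$-order.

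A pair $(\la,\um)$ is \emph{$(K,\varepsilon)$-close} to the pattern if $\la=\bigcup\la^i$ and $\um=\bigcup\um^i$, where $\la^i$ consists of $r_i$ parts within $\varepsilon K$ of $Ka_i$, and $\um^i$ of $t_i$ parts within $\varepsilon K$ of $Kb_i$.

A \emph{model} consists of $V=\bigoplus V_i$, $L$ and $J$ as above, with $J_i^u\subseteq L_i^u$ for $u=x,y$, such that the characteristic polynomials $g_i$ of $y$ on $V_i$ are pairwise coprime, of degrees $r_i$ and slopes $s_i$. Its \emph{shapes} are the shapes of $x$ on $L_i^x/J_i^x$ and of $y$ on $L_i^y/J_i^y$. We write $g_I=\prod_{i\in I}g_i$ and $r_I=\sum_{i\in I}r_i$.

\begin{proposition}\label{prop:model}
For a generic pattern there are a rational $\varepsilon>0$ and $K_0$ with the following property. If $K\ge K_0$, the field $\FF$ is infinite, and a $(K,\varepsilon)$-close pair $(\la,\um)$ commutes over $\FF$, then there is a model over $\FF$ with shapes $\la^i$, $\um^i$.
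\end{proposition}

\begin{proof}
Let $\mathcal B$ be the finite set of all $a_i/s$, where $s$ runs over the positive fractions with numerator at most $l$ and denominator at most $k$. It contains all $a_i$ and $b_i$. Choose $\varepsilon$ so that distinct elements of $\mathcal B\cup\{0\}$ differ by more than $10k\varepsilon$. Parts from different $\la^i$ then differ by at least $\Delta=\lfloor\varepsilon K\rfloor$.

Take an admissible $A$ of shape $\um$, and put $V=\KK^k$, $y=A$, $L=\OO^k$, $J=\Phi\OO^k$. Let $\epsilon_i\in\cA$ be the coordinate idempotent belonging to $\la^i$, and let $\chi_i$ be the characteristic polynomial of the corresponding diagonal block of $A$. By Lemma \ref{lem:det} we may add to $A$ a combination $x^c\sum\theta_i\epsilon_i$ with $\theta_i\in\FF$. If the differences $\theta_i-\theta_j$ avoid finitely many values, then roots of different $\chi_i$ differ by elements of valuation at most $c$. So we may assume that (H) applies to $\prod\chi_i$.

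Since $\chi_A\equiv\prod\chi_i\pmod{x^\Delta}$, we obtain a coprime factorization $\chi_A=\prod g_i$ and a decomposition $V=\bigoplus V_i$, with $\pr_i\in x^{-O(1)}\cA$. For $j\ne i$ we have $\epsilon_i\cA\epsilon_j\cA\epsilon_i\subseteq x^\Delta\cA$. Hence $X\mapsto\epsilon_iX\epsilon_i$ is multiplicative modulo $x^\Delta\cA$, and (H) gives
$$\epsilon_i\pr_i\epsilon_i\in\epsilon_i+x^{\Delta-O(1)}\cA .$$
So for large $K$ the map $\epsilon_i\colon V_i\to\epsilon_iV$ is an isomorphism, and its inverse $\pr_i(\epsilon_i\pr_i\epsilon_i)^{-1}$ lies in $x^{-O(1)}\cA$. Up to bounded powers of $x$, it identifies $\pr_iL$ and $L\cap V_i$ with $\epsilon_iL$, and similarly for $J$. Thus Lemma \ref{lem:split} applies to $u=x$, with intervals within $2\varepsilon K$ of $Ka_i$. This shows that $\la^i$ is the shape of $x$ on $L_i^x/J_i^x$.

Now split each $V_i$ into the spaces $e_sV_i$, and group the nonzero ones according to the value $\beta=a_i/s\in\mathcal B$. By \eqref{eq:power}, Lemma \ref{lem:split} applies to this decomposition and $u=y$, with intervals within $3k\varepsilon K$ of $K\beta$. So $\um$ has a part in each interval, and each $\beta$ that occurs equals some $b_j$. By genericity, $a_i/s=b_j$ forces $j=i$ and $s=s_i$. Hence $g_i$ has slope $s_i$, the groups are the $V_i$ themselves, and $\um^i$ is the shape of $y$ on $L_i^y/J_i^y$.
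\end{proof}

\begin{lemma}\label{lem:cyclic}
In a model, let $r_i=1$ and $i\notin I$. Then
$$[\pr_i(L\cap V_{I\cup\{i\}}):L\cap V_i]\le v(\Res(g_i,g_I)).$$
If equality holds, then $L\cap V_I\cong R/(g_I)$. The same is true for $\widetilde L$.
\end{lemma}

\begin{proof}
Put $\Lambda=L\cap V_I$. The quotient of the two lattices on the left is cyclic. It is isomorphic to $\pr_I(L\cap V_{I\cup\{i\}})/\Lambda$, which is contained in $g_i^{-1}\Lambda/\Lambda$. This gives the inequality. In the case of equality, $\Lambda/g_i\Lambda$ is cyclic, and so is $\Lambda$ by Nakayama's lemma. It is killed by $g_I$ and has rank $\deg g_I$ over $\OO$.
\end{proof}

\section{A pattern that forces a quadratic relation}\label{sec:pattern}

From now on $\FF$ has characteristic $0$. Let $(d_1,\ldots,d_5)=(100,98,100,102,100)$. We use the following pieces.
\begin{center}
\begin{tabular}{|c||c|c|c|c|}
\hline
piece & $c_1,\ldots,c_5$ & $\ell_0,\ldots,\ell_3$ & $f_1,f_2$ & $o_1,\ldots,o_{704}$\\
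\hline
$(r,t)$ & $(d_j,d_j-1)$ & $(1,1)$ & $(100,300)$ & $(1,10^4)$\\
\hline
\end{tabular}
\end{center}
Let $\Out$ be the set of the $o_j$, and $\In$ the set of the other pieces. We require the two orders to be
\begin{align*}
y:&\quad c_1,c_2\mid f_1,c_3,c_4\mid \ell_0,c_5\mid f_2,\ell_1,\ell_2\mid \ell_3,o_1,\ldots,o_{704},\\
x:&\quad o_1,\ldots,o_{704},f_1,f_2,\ell_0,c_1,\ell_1,c_2,c_3,\ell_2,c_4,c_5,\ell_3 .
\end{align*}
We also require that the numbers $n_j=b_{c_j}/d_j$ satisfy $n_1n_3=n_2n_4$.

Such patterns exist. With $d=100$, take
$$b_{c_1}=1,\qquad b_{c_2}=1-\frac1{d^2},\qquad b_{c_3}=\Big(1-\frac3{d^2}\Big)b_{c_2},\qquad b_{c_4}=\frac{d^2-4}{d^2-1}\,b_{c_3}.$$
Then $n_1n_3=n_2n_4$ and $b_{c_1}>\ldots>b_{c_4}>a_{c_1}>\ldots>a_{c_4}$. Choose $b_{\ell_0}\in(a_{c_1},b_{c_4})$, $b_{\ell_1}\in(a_{c_2},a_{c_1})$, $b_{\ell_2}\in(a_{c_4},a_{c_3})$ and $b_{\ell_3}=1/2$. Choose the remaining $b_i>1/4$ according to the $y$-order. The inequalities are strict, so we can perturb all the $b_i$ except $b_{c_3}$ freely, and then solve for $b_{c_3}$. This makes the pattern generic.

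The initial segments of the $y$-order that end at the four bars have
$$r_I=w_1,w_2,w_3,w_4=198,\ 500,\ 601,\ 703 .$$
Put $w_0=0$ and $\psi(n)=4\sum_{\tau=1}^4\min(n,w_\tau)$. Let $I_i^u$ be the set of predecessors of $i$ in the $u$-order, and let
$$\varphi(i,I)=2\sum_{j\in I}\min(r_it_j,r_jt_i)+\psi(r_I+r_i)-\psi(r_I).$$
For $j\le4$ we have $I^y_{c_j}\subseteq I^x_{c_j}$. Denote the difference by $\Gamma_j$, and put $\rho_j=r_{\Gamma_j}$. All pieces in $\Gamma_j$ have slope at least $1$. Those of slope $1$ are
\begin{equation}\label{eq:lines}
\ell_0\ \text{ for } j=1,\qquad \ell_0,\ell_1\ \text{ for } j=2,3,\qquad \ell_0,\ell_1,\ell_2\ \text{ for } j=4 .
\end{equation}
Let $m_1=m_2=16$ and $m_3=m_4=12$. For positive integers $N_1,\ldots,N_4$ we consider the following linear conditions.
\begin{enumerate}
\item[(a)] $|\la^i|-|\um^i|=\varphi(i,I_i^y)-\varphi(i,I_i^x)$ for every piece $i$.
\item[(b)] For $j\le4$, all parts of $\la^{c_j}$ equal $(d_j-1)N_j+m_j$, and all parts of $\um^{c_j}$ equal $d_jN_j+2\rho_j$.
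\end{enumerate}

We will show that they force $N_1N_3=N_2N_4$. Denote by $\gamma_i$ the coefficient of $xy^{r_i-1}$ in $g_i$, and put $\gamma_I=\sum_{i\in I}\gamma_i$. Then $\gamma_i=0$ if $s_i>1$, and $\gamma_i\ne0$ if $s_i=1$. The idea is that (a) gives linear equations for the $\gamma_i$ with constant coefficients, while (b) gives linear equations in which the $N_j$ appear as coefficients.

We call a model \emph{standard} if $L=\fa_1e$ and $\widetilde L=\fa_2\widetilde e$, where $e$ and $\widetilde e$ generate $V$ and $V^*$ over $\KK[y]$, and $\fa_1,\fa_2$ are ideals of $R$ that contain $g_\In$ and $g_\Out$. We then write $D_\nu=R/\fa_\nu$ and $D=D_1\oplus D_2$.

\begin{lemma}\label{lem:standard}
The shapes of a model satisfy {\rm(a)} if and only if the model is standard and
\begin{equation}\label{eq:psi}
\dim D/g_ID=\psi(r_I)
\end{equation}
for every initial segment $I$ of $\In$ in the $y$-order and every initial segment $I$ of $\Out$.
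\end{lemma}

\begin{proof}
By duality, in any model
$$|\la^i|-|\um^i|=[L_i^x:L_i^y]+[\widetilde L_i^x:\widetilde L_i^y].$$
Two pieces that are ordered differently in the two orders have different slopes. For such pieces $v(\Res(g_i,g_j))=\min(r_it_j,r_jt_i)$.

Assume (a). For $i=o_{704}$ it says that Lemma \ref{lem:cyclic} with $I=\In$ is an equality for both $L$ and $\widetilde L$. For $i=\ell_3$ it says the same with $I=\Out$. So there are generators $e'$ of $V_\In$ and $e''$ of $V_\Out$ with
$$L\cap V_\In=Rg_\Out e',\qquad L\cap V_\Out=Rg_\In e''.$$
Since $g_\Out L\subseteq L\cap V_\In$, we have $\pr_\In L\subseteq Re'$. Likewise $\pr_\Out L\subseteq Re''$. The two projections therefore give two embeddings of $L/(Rg_\Out e'\oplus Rg_\In e'')$ into the ring $R/(g_\In,g_\Out)$. This ring is local and self-injective, so the embeddings differ by a unit. After multiplying $e''$ by a unit, they coincide. Then $L=\fa_1(e'+e'')$, where $\fa_1\subseteq R$ is the preimage of their common image. The same argument applies to $\widetilde L$, so the model is standard.

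In any standard model we have, for $I=I_i^u$,
\begin{equation}\label{eq:colon}
L_i^u=g_I\,(\fa_1:g_I)\,\pr_ie .
\end{equation}
Since $R/(\fa_1:g_I)\cong g_ID_1$, it follows that
$$[R\pr_ie:L_i^u]=v(\Res(g_i,g_I))+\dim g_ID_1/g_ig_ID_1,$$
and similarly for $\widetilde L$. If $I$ contains $\In$ or $\Out$, then $g_ID=0$ and $\psi(r_I+r_i)=\psi(r_I)$. So (a) for the piece $i$ is equivalent to
$$\dim g_ID/g_ig_ID=\psi(r_I+r_i)-\psi(r_I),$$
where $I=I_i^y$ if $i\in\In$, and $I=I_i^x$ if $i\in\Out$. These equations are the successive differences of \eqref{eq:psi}.
\end{proof}

Consider a piece $i=c_j$, and write $d=d_j$. Give $x$ the weight $d$ and $y$ the weight $d-1$. Then
$$g_i=y^d-\theta x^{d-1}+\gamma_ixy^{d-1}+\ldots,\qquad\theta\in\FF\setminus\{0\},$$
where the omitted monomials have weight at least $d(d-1)+2$ and degree at least $d$. The field $\KK[y]/(g_i)$ is totally ramified and equals $\FF((z))$, where $z=x/y$. In this field
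\begin{equation}\label{eq:branch}
x=zy,\qquad y=\theta z^{d-1}\big(1-\gamma_iz+O(z^2)\big).
\end{equation}
The subring $\OO_i=R/(g_i)$ contains $z^{(d-1)(d-2)}\FF[[z]]$, and its elements have no term linear in $z$.

We call a monic polynomial $H\in\FF[[y]][x]$ of degree $m\le16$ \emph{steep} if $H\in x^m+\mm^{m+1}$. Equivalently, all its roots have order greater than $1$ in $y$. In $\FF((z))$ such a polynomial equals $x^m(1+O(z^2))$.

\begin{lemma}\label{lem:cusp}
Suppose that a model satisfies {\rm(a)}. Let $i=c_j$ with $j\le4$, and let $I=I_i^y$. Suppose that $g_ID_\nu$ is killed by a steep polynomial $H_\nu$ for $\nu=1,2$, and that $\deg H_1+\deg H_2=m_j$. Put $a=(d_j-1)N_j+m_j$ and $b=d_jN_j+2\rho_j$. Then {\rm(b)} holds for $j$ if and only if $J_i^x=x^aL_i^x$ and
$$\Omega_j=\frac{x^a\,g_{\Gamma_j}^2}{y^b\,H_1H_2}$$
is a unit of $\OO_i$.
\end{lemma}

\begin{proof}
The ideal $(\fa_\nu:g_I)\OO_i$ contains $H_\nu\OO_i$, which has colength $d_j\deg H_\nu$. By \eqref{eq:psi}, the colengths of the two larger ideals add up to $d_jm_j$. So both inclusions are equalities. By \eqref{eq:colon}, the lattices $L_i^u$ and $\widetilde L_i^u$ are free of rank one over $\OO_i$, and
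$$L_i^y=H_1g_{\Gamma_j}^{-1}L_i^x,\qquad \widetilde L_i^y=H_2g_{\Gamma_j}^{-1}\widetilde L_i^x .$$
The dual of the second equation is $J_i^y=H_2^{-1}g_{\Gamma_j}J_i^x$. Condition (b) means that $J_i^x=x^aL_i^x$ and $J_i^y=y^bL_i^y$. If the first of these holds, then $J_i^y=\Omega_jy^bL_i^y$.
\end{proof}

\begin{proposition}\label{prop:nec}
If the shapes of a model satisfy {\rm(a)} and {\rm(b)}, then $N_1N_3=N_2N_4$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:standard} the model is standard, and $\dim D=\psi(704)=8008<10^4$. So each $g_{o_j}$ acts on $D$ as $y$. By \eqref{eq:psi} for $\Out$, the shape of $y$ on $D$ is $(w_4^4,w_3^4,w_2^4,w_1^4)$.

For $0\le\tau\le4$, let $m_{\nu\tau}$ be the number of Jordan blocks of $y$ on the cyclic module $y^{w_\tau}D_\nu$. Then $m_{1\tau}+m_{2\tau}=16-4\tau$. By Nakayama's lemma, this module is killed by a monic polynomial $H_{\nu\tau}\in\FF[[y]][x]$ that is congruent to $x^{m_{\nu\tau}}$ modulo $y$.

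\emph{Step 1: all $H_{\nu\tau}$ are steep.} A root $\xi$ of $H_{\nu0}$ cannot have order $100/99$ in $y$, since $\deg H_{\nu0}\le16$. Hence $\ord g_{c_1}(\xi,y)=\min(100,\,99\ord\xi)$, and
$$\dim D_\nu/g_{c_1}D_\nu\le\dim R/(H_{\nu0},g_{c_1})=\sum_\xi\ord g_{c_1}(\xi,y)\le100\,m_{\nu0}.$$
The left sides add up to $\psi(100)=1600$, so equality holds. Thus $H_{\nu0}$ is steep.

All blocks of $y$ on $y^{w_\tau}D_\nu$ have size at least $17$. By a dimension count, the quotient of this module by $y^{17}$ is $R/(y^{17},H_{\nu\tau})$. So $H_{\nu0}\in(y^{17},H_{\nu\tau})$, and $\ord H_{\nu0}(\xi)\ge17$ for every root $\xi$ of $H_{\nu\tau}$. If $\ord\xi\le1$, we would have $\ord H_{\nu0}(\xi)=m_{\nu0}\ord\xi\le16$. Hence $H_{\nu\tau}$ is steep.

\emph{Step 2: if $I$ ends at the $\tau$-th bar, then $\gamma_I=0$.} Modulo $H_{\nu0}$ we have $x^{16}\in y\mm^{16}$, and therefore
\begin{equation}\label{eq:reduce}
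\mm^{n+1}=y\mm^n\ \text{ for } n\ge16,\qquad x^n\in\mm^{n+2}\ \text{ for } n\ge32 .
\end{equation}
Apply the second relation to the terms $\theta x^{d_j-1}$. It shows that each $g_i$ is congruent modulo $H_{\nu0}$ to a series whose lowest homogeneous part is $y^{r_i}+\gamma_ixy^{r_i-1}+\ldots$. Multiplying these and using $x^{16}\in y\mm^{16}$ and the first relation, we get
$$g_I\equiv y^{w_\tau-16}G_\nu\pmod{H_{\nu0}},$$
where $G_\nu$ has lowest homogeneous part $G_\nu^*=y^{16}+\gamma_Ixy^{15}+\ldots$.

The cyclic module $E=y^{w_\tau-16}D_\nu$ is killed by $H_{\nu,\tau-1}$ and by $y^{16}H_{\nu\tau}$. The lowest parts of $H_{\nu,\tau-1}$ and $G_\nu$ are coprime. Therefore they generate the ideal of lowest parts of $(H_{\nu,\tau-1},G_\nu)$, and
$$\dim E/G_\nu E\le\dim R/(H_{\nu,\tau-1},G_\nu)=16\,m_{\nu,\tau-1}=\dim E/y^{16}E .$$
That is, $\dim D_\nu/g_ID_\nu\le\dim D_\nu/y^{w_\tau}D_\nu$. By \eqref{eq:psi}, equality holds for both $\nu$. So the annihilator of $E$ is contained in $(H_{\nu,\tau-1},G_\nu)$.

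Choose $\nu$ with $m_{\nu,\tau-1}\ge m+2$, where $m=m_{\nu\tau}$. Taking the lowest part of $y^{16}H_{\nu\tau}$, we obtain
$$x^my^{16}\equiv F\,G_\nu^*\pmod{x^{m+2}}$$
for a form $F$ of degree $m$. Then $x^m$ divides $F$, so $F=x^m$ and $\gamma_I=0$.

In particular,
\begin{equation}\label{eq:bars}
\gamma_{c_1}+\gamma_{c_2}=0,\qquad\gamma_{c_3}+\gamma_{c_4}=0,\qquad\gamma_{\ell_1}+\gamma_{\ell_2}=0 .
\end{equation}

\emph{Step 3: the equations from {\rm(b)}.} For $j=1,2$, Lemma \ref{lem:cusp} applies with $H_\nu=H_{\nu0}$. For $j=3,4$ and $I=I^y_{c_j}$ we have $r_I\ge w_1+100$, so $g_ID_\nu\subseteq y^{w_1}D_\nu$ by \eqref{eq:reduce}. In this case the lemma applies with $H_\nu=H_{\nu1}$.

In $\FF((z))$ we have $g_{\Gamma_j}=y^{\rho_j}(1+\gamma_{\Gamma_j}z+O(z^2))$ and $H_1H_2=x^{m_j}(1+O(z^2))$. By \eqref{eq:branch},
$$\Omega_j=\Big(\frac{z^{d_j-1}}{y}\Big)^{N_j}\big(1+2\gamma_{\Gamma_j}z+O(z^2)\big)
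=\theta^{-N_j}\big(1+(N_j\gamma_{c_j}+2\gamma_{\Gamma_j})z+O(z^2)\big).$$
Since $\Omega_j\in\OO_{c_j}$, we get $N_j\gamma_{c_j}=-2\gamma_{\Gamma_j}$.

Put $p=\gamma_{\ell_0}\ne0$ and $p'=\gamma_{\ell_0}+\gamma_{\ell_1}$. By \eqref{eq:lines} and \eqref{eq:bars}, the four numbers $\gamma_{\Gamma_j}$ are $p,p',p',p$. The first two equations of \eqref{eq:bars} become
$$\frac p{N_1}+\frac{p'}{N_2}=0,\qquad\frac{p'}{N_3}+\frac p{N_4}=0 .$$
Hence $N_1N_3=N_2N_4$ in $\FF$, and so in $\ZZ$.
\end{proof}

Next we show that the quadratic relation is also sufficient.

\begin{proposition}\label{prop:suf}
Let $\varepsilon>0$ be small and $K$ large. Suppose that $N_1N_3=N_2N_4$ and $|N_j-Kn_j|\le\varepsilon K/200$ for $j\le4$. Then there is a $(K,\varepsilon)$-close pair that commutes over $\QQ$ and satisfies {\rm(a)} and {\rm(b)}.
\end{proposition}

\begin{proof}
Let $\FF=\QQ$. Put
$$g_{o_j}=y-jx^{10^4},\qquad g_{f_j}=y^{100}-jx^{300},\qquad g_{c_5}=y^{100}-xy^{99}-5x^{99},$$
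and $g_{\ell_j}=y+\gamma_{\ell_j}x$, where
$$\gamma_{\ell_0}=1,\qquad\gamma_{\ell_2}=-\gamma_{\ell_1}=1+N_2/N_1,\qquad\gamma_{\ell_3}=1/2 .$$
For $j\le4$, let $g_{c_j}$ be the minimal polynomial over $\KK$ of $y\in\QQ((z))$, where
\begin{equation}\label{eq:param}
y=j\,z^{d_j-1}\prod_{\ell_h\in\Gamma_j}(1+\gamma_{\ell_h}z)^{2/N_j},\qquad x=zy .
\end{equation}
The $g_i$ have the required degrees and slopes. Roots of different $g_i$ have different leading terms, so all resultants have bounded valuations. By \eqref{eq:branch} we have $\gamma_{c_j}=-2\gamma_{\Gamma_j}/N_j$ for $j\le4$. Since $N_1N_3=N_2N_4$, it follows that $\gamma_I=0$ for all four segments $I$ ending at a bar.

Let $\fa=(x^8,x^6y^{w_1},x^4y^{w_2},x^2y^{w_3},y^{w_4})$ and $D_0=R/\fa$. We claim that
\begin{equation}\label{eq:half}
\dim D_0/g_ID_0=\dim D_0/y^{r_I}D_0=\psi(r_I)/2
\end{equation}
for all segments $I$ in Lemma \ref{lem:standard}. For $\Out$ this is clear.

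For a nonempty segment of $\In$ write $w=r_I$. Then $g_I\equiv y^{w-8}G\pmod{x^8}$, where $G\in\mm^8$ and $G\equiv y^8+\gamma_Ixy^7\pmod{x^2}$. In particular $y^{16}\in(x^8,G)$. Let $\tau$ be the least index with $h=w_\tau-w+8>0$, and put $m=8-2\tau$ and $E=y^{w-8}D_0$. Then
$$\dim E/GE=\dim R/(x^{m+2},x^my^h,G)=8m+\dim R/(x^2,\,y^h,\,y^8+\gamma_Ixy^7).$$
The last term equals $2\min(h,8)$, unless $h=8$ and $\gamma_I\ne0$. But $h=8$ means that $I$ ends at a bar. So $\dim E/GE=\dim E/y^8E$, which proves \eqref{eq:half}. In particular, $\fa$ contains $g_\In$ and $g_\Out$.

Let $g=g_\In g_\Out$ and $V=\KK[y]/(g)$, and let $L$ be the image of $\fa$ in $R/(g)\subseteq V$. The dual of $R/(g)$ is generated over $R$ by one element $e^*$. Let $J^0\subseteq V$ be the dual of $\fa e^*$, and put $J=\kappa J^0$. Here $\kappa=(\kappa_i)$ is the following unit of $\prod\KK[y]/(g_i)$. If $i=c_j$ with $j\le4$, then $L_i^x$ and $(J^0)_i^x$ are free of rank one over $\OO_i$, by \eqref{eq:colon} and duality. We choose $\kappa_i$ so that $J_i^x=x^{(d_j-1)N_j+m_j}L_i^x$. For all other pieces we take $\kappa_i=x^{\lfloor Ka_i\rfloor}$.

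Up to bounded powers of $x$, both $L$ and $J^0$ agree with $\bigoplus R/(g_i)$. Together with \eqref{eq:power}, this shows that Lemma \ref{lem:split} applies to both $x$ and $y$. The intervals lie within $O(1)$ of $(d_j-1)N_j$ and $d_jN_j$ for $c_1,\ldots,c_4$, and within $O(1)$ of $Ka_i$ and $Kb_i$ for the other pieces. So the shapes of $x$ and $y$ on $L/J$ form a $(K,\varepsilon)$-close pair, and $\la^i$, $\um^i$ are the shapes of our model. The model is standard with $\fa_1=\fa_2=\fa$, so (a) holds by \eqref{eq:half} and Lemma \ref{lem:standard}.

As in Step 3 above, Lemma \ref{lem:cusp} applies, now with $H_1=H_2=x^{m_j/2}$. The series $g_{f_h}/y^{100}$ and $g_{o_h}/y$ are congruent to $1$ modulo $z^{(d_j-1)(d_j-2)}$, so they are units of $\OO_{c_j}$. Hence, up to a unit,
$$\Omega_j=\Big(\frac{z^{d_j-1}}y\Big)^{N_j}\prod_{\ell_h\in\Gamma_j}(1+\gamma_{\ell_h}z)^2=j^{-N_j}$$
by \eqref{eq:param}. This proves (b).
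\end{proof}

\section{Diophantine equations in the sizes of the blocks}\label{sec:main}

\begin{theorem}\label{thm:main}
For every $P\in\ZZ[z_1,\ldots,z_n]$ there exist $k$ and a semilinear set $\Sigma\subseteq\NN^n\times\NN^k\times\NN^k$ with the following property. For every field $\FF$ of characteristic $0$ and every $z\in\NN^n$,
$$P(z)=0\quad\Longleftrightarrow\quad(z,\la,\um)\in\Sigma\ \text{ for some }(\la,\um)\in\cC_k(\FF).$$
\end{theorem}

\begin{proof}
After introducing more natural unknowns, we can replace $P(z)=0$ by linear equations and equations of the form $z_iz_j=z_m$. Introduce further natural unknowns $K\ge1$, $E$ and $\bar z_i$, and replace the nonlinear equations by
$$E\cdot E=K\cdot1,\qquad \bar z_iE=Kz_i,\qquad\bar z_i\bar z_j=Kz_m .$$
The first two say that $K=E^2$ and $\bar z_i=Ez_i$, and then the third says that $z_iz_j=z_m$. Each nonlinear equation now has the form $XY=KZ$, with the same $K$. Since $E$ can be taken as large as we like, we may also impose $K\ge K_1$ and $X,Y,Z\le\varepsilon_1K$, for any fixed $K_1$ and rational $\varepsilon_1>0$.

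Take one copy of the pattern of Section \ref{sec:pattern} for each equation $XY=KZ$. Scale the copies so that they follow one another in both orders. Perturb them as before so that their union is generic, and rescale so that all $n_j$ are integers. Let $\varepsilon$ be small enough for Proposition \ref{prop:model}, applied to the union, and for Proposition \ref{prop:suf}. For the copy belonging to $XY=KZ$ put
$$N_1=n_1K,\quad N_2=n_2(K+X),\quad N_3=n_3(K+X+Y+Z),\quad N_4=n_4(K+Y).$$
Then
$$N_1N_3-N_2N_4=n_1n_3\,(KZ-XY).$$
Choose $K_1$ large enough for both propositions, and $\varepsilon_1$ so small that $|N_j-Kn_j|\le\varepsilon K/200$ in every copy.

Let $k$ be the larger of $\sum r_i$ and $\sum t_i$, taken over the union. Let $\Sigma$ be the set of all $(z,\la,\um)$ for which the additional unknowns can be chosen so that the linear equations and inequalities above hold, the pair $(\la,\um)$ is $(K,\varepsilon)$-close to the union, and (a) and (b) hold for every copy. All these conditions are linear, so $\Sigma$ is semilinear.

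If $P(z)=0$, we take the direct sum of the commuting pairs given by Proposition \ref{prop:suf} and extend scalars from $\QQ$ to $\FF$.

Conversely, let $(z,\la,\um)\in\Sigma$ and $(\la,\um)\in\cC_k(\FF)$. Proposition \ref{prop:model} gives a model of the union. Let $I$ be one of the copies, and let $I^-$ and $I^+$ be the unions of the earlier and of the later copies. The lattices $\pr_I(L\cap V_{I\cup I^+})$ and $\pr_I(J\cap V_{I\cup I^-})$ form a model of $I$ with the same $L_i^u$ and $J_i^u$. By Proposition \ref{prop:nec}, the equation $XY=KZ$ of this copy holds. Hence $P(z)=0$.
\end{proof}

\begin{corollary}\label{cor:main}
There is an integer $k$ such that, for every field $\FF$ of characteristic $0$, no algorithm decides whether a given linear subset of $\NN^{2k}$ meets $\cC_k(\FF)$. In particular, $\cC_k(\FF)$ is not a finite Boolean combination of linear inequalities and congruences.
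\end{corollary}

\begin{proof}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{mat}, there is a polynomial $P$ such that the set of all $m$ for which $P(m,z_2,\ldots,z_n)=0$ has a natural solution is not recursive. Take $k$ and $\Sigma$ from Theorem \ref{thm:main}. Given $m$, we can compute the set
$$\{(\la,\um);\ (m,z_2,\ldots,z_n,\la,\um)\in\Sigma\text{ for some } z_2,\ldots,z_n\}$$
as a finite union of linear sets. It meets $\cC_k(\FF)$ exactly when the equation has a solution. This proves the first claim. The second follows, because the emptiness of an intersection of semilinear sets is decidable.
\end{proof}

\section{Examples}

\begin{example}\rm
Take a generic pattern with two pieces, where $(r_1,t_1)=(1,s)$, $(r_2,t_2)=(1,1)$, $a_1>a_2$ and $b_1<b_2$. Here $v(\Res(g_1,g_2))=1$. For a close commuting pair, Proposition \ref{prop:model} and Lemma \ref{lem:cyclic} show that the largest part of $\um$ is $\lambda_2$, $\lambda_2+1$ or $\lambda_2+2$. Each of $L$ and $\widetilde L$ contributes at most $1$. This matches Oblak's formula \cite{oblak} for the maximal index of nilpotency, in which each larger block contributes $2$.
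\hfill$\square$
\end{example}

\begin{example}\rm
Let $q$ be a power of an odd prime $p$. By \cite{bw}, the shapes $(n,n)$ and $(n+1,n-1)$ commute over $\FF_q$ exactly when $p(q^2-1)/2$ does not divide $n$. So the congruences in Theorem \ref{thm:finite} are needed already for $k=2$, and their moduli cannot be chosen independently of the field.
\hfill$\square$
\end{example}

\begin{example}\rm
Whether one given pair of partitions commutes over $\mathbb C$ can be decided by elimination theory. Corollary \ref{cor:main} concerns families of pairs. The value of $k$ that our proof gives is large: a single copy of the pattern has $1408$ parts in $\la$ and about $7\cdot10^6$ parts in $\um$. We do not know the least $k$ for which $\cC_k(\mathbb C)$ fails to be semilinear. Our results also leave open the case of infinite fields of positive characteristic.
\hfill$\square$
\end{example}

\end{document}
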